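\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\parskip\medskipamount

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\supp}{supp}
\newcommand{\free}[1]{\mathcal{F}(#1)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\begin{document}
\title[Free spaces and the Metric Approximation Property]{Lipschitz-free spaces over subsets of finite-dimensional spaces and the Metric Approximation Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
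Let $X$ be a finite-dimensional real normed space. The Lipschitz-free space $\free{M}$ has the Metric Approximation Property for every $M\subseteq X$ if and only if $\dim X\le3$ or $X$ is Euclidean. This answers a question of Godefroy. For arbitrary $X$, the property holds if $M$ is closed and is a $C^1$-submanifold off a closed $\mathcal H^2$-null set. It can fail for a differentiable Lipschitz hypersurface that is smooth off a plane.
\end{abstract}

\maketitle

\section{Introduction}

Given a metric space $M$ with base point $0$, let $\Lip_0(M)$ be the space of real Lipschitz functions on $M$ that vanish at $0$, normed by the Lipschitz constant. The evaluation functionals $\delta(x)$, $x\in M$, generate a predual $\free M$ of $\Lip_0(M)$, called the Lipschitz-free space over $M$. The map $\delta$ is an isometry, and a Lipschitz map $\Phi$ from $M$ to a Banach space with $\Phi(0)=0$ factors through $\delta$ by an operator of norm $\Lip(\Phi)$; see \cite{weaver}. A Banach space has the $\lambda$-bounded approximation property ($\lambda$-BAP) if its identity is a limit, uniformly on compact sets, of finite-rank operators of norm at most $\lambda$. The $1$-BAP is the metric approximation property (MAP).

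Godefroy and Kalton \cite{GK} proved that $\free X$ has the MAP for every finite-dimensional normed space $X$. For general metric spaces much less is true. The free space over a compact set can fail the approximation property \cite{GO}, and according to a recent preprint \cite{OAI} the free space over a uniformly discrete set can fail the BAP. For subsets $M$ of an $N$-dimensional space, Lancien and Perneck\'a \cite{LP} obtained the $CN$-BAP, and the $C\sqrt N$-BAP for the Euclidean norm. Godefroy \cite{G} asked whether $\free M$ always has the MAP in this setting.

Positive answers are known for several classes of sets. They include closed countable sets \cite{dalet} and, more generally, closed purely $1$-unrectifiable sets \cite{AGPP}, as well as compact sets admitting suitable almost-retractions, such as compact convex sets \cite{PS}. The work closest to ours is that of Smith and Talimdjioski \cite{ST}, who established the MAP for closed $C^1$-submanifolds and any norm. They asked whether the $C^1$ hypothesis can be dropped, in particular for unit spheres in dimension at least three. To our knowledge, Godefroy's question has remained open even for the Euclidean norm. We determine the spaces for which the answer is positive.

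\begin{thm}\label{thm:main}
For a finite-dimensional real normed space $X$, the following are equivalent.
\begin{enumerate}
\item $\free M$ has the MAP for every non-empty $M\subseteq X$.
\item $\free M$ has the MAP for every non-empty compact $M\subseteq X$.
\item Either $\dim X\le 3$, or the norm of $X$ comes from an inner product.
\end{enumerate}
\end{thm}

This covers all unit spheres in dimension three. By John's theorem, it also gives the $\sqrt N$-BAP for every subset of every $N$-dimensional space. Our second result holds for all norms and contains the main theorem of \cite{ST}. Here $\mathcal H^2$ is two-dimensional Hausdorff measure.

\begin{thm}\label{thm:sing}
Let $M$ be a closed subset of a finite-dimensional normed space. Suppose that $\mathcal H^2$-almost every point of $M$ has a neighbourhood in $M$ that is either a $C^1$-submanifold or bi-Lipschitz equivalent to a subset of $\R^2$. Then $\free M$ has the MAP.
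\end{thm}

Thus Lipschitz surfaces are allowed, and so are singular sets of dimension less than two. The next result shows that both dimensions are sharp, and that $C^1$ cannot be weakened to `Lipschitz and differentiable' in \cite{ST}.

\begin{thm}\label{thm:graph}
Let $X$ be a four-dimensional normed space with a $1$-complemented non-Euclidean hyperplane, for instance $\ell_p^4$ with $p\ne2$. There is an everywhere differentiable Lipschitz function on a hyperplane of $X$, of class $C^\infty$ off a two-dimensional subspace, whose graph $M\subseteq X$ is such that $\free M$ fails the MAP.
\end{thm}

For the positive results, a minimax argument lets us work with one measure at a time, and we then smooth along the decomposability bundle of Alberti and Marchese \cite{AM}. The counterexamples use a trace argument, in the tradition of Enflo \cite{enflo}. Their starting point is Kakutani's theorem on complemented planes, which was used in \cite{ST} to show the limits of the method of \cite{PS}.

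Section \ref{sec:anc} collects the tools for the positive results, which are proved in Section \ref{sec:pos}. The counterexamples are built in Section \ref{sec:neg}, which does not depend on the two preceding sections. Section \ref{sec:open} lists some open problems.

\section{Ancillary results}\label{sec:anc}

In this section and the next, $X$ is a finite-dimensional normed space, $M\subseteq X$ is closed and contains $0$, and $K\subseteq M$ is compact. We regard $\free M$ as a subspace of $\free X$. An auxiliary inner product on $X$ is fixed, for use in orthogonal projections and mollifiers. The letter $C$ denotes constants that depend only on $X$ and this inner product. Balls $B(x,r)$ are closed, and measures are finite and Borel. A map has \emph{finite rank} if its range spans a finite-dimensional space.

We need the following facts from \cite[Theorem 1.1, Proposition 2.9, Sections 5 and 6]{AM}. Vector measures whose divergence is a measure are called normal $1$-currents there.

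\begin{thm}[Alberti and Marchese]\label{thm:AM}
To each positive measure $\mu$ on $X$ corresponds a Borel family of subspaces $V(x)=V(\mu,x)$ of $X$ with the following properties.
\begin{enumerate}
\item[(a)] If $f$ is Lipschitz on $X$, then for $\mu$-a.e.\ $x$ there is a linear map $d_Vf(x)$ on $V(x)$ with $f(x+v)=f(x)+d_Vf(x)v+o(\nm v)$, $v\in V(x)$.
\item[(b)] If $\nu\ll\mu$, then $V(\nu,x)=V(\mu,x)$ for $\nu$-a.e.\ $x$.
\item[(c)] If $T$ is an $X$-valued measure and $\dv T$ is a measure, then $\frac{\mathrm dT}{\mathrm d\mu}(x)\in V(x)$ for $\mu$-a.e.\ $x$. If $T=\tau|T|$ and $\dv T=0$, then $\int\partial_{\tau(y)}g(y)\dd|T|(y)=0$ for every compactly supported Lipschitz function $g$.
\item[(d)] If $\tau$ is a bounded Borel field with $\tau(x)\in V(x)$ for $\mu$-a.e.\ $x$, then $\dv(\tau\mu+S)=0$ for some $X$-valued measure $S\perp\mu$.
\end{enumerate}
\end{thm}

Let $P(x)$ be the orthogonal projection onto $V(x)$. Our first lemma smooths $\delta$ with almost no loss in the directions of $V(x)$.

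\begin{lem}\label{lem:smooth}
Let $\mu\neq0$ be a positive measure on $K$ and let $0<\kappa\le1$. For $0<r<1$ there are a smooth finite-rank map $\Phi_r\colon\{x:\dist(x,K)<r/8\}\to\free M$, a Borel function $\gamma_r\ge0$ on $K$, and measures $\nu_{x,r}\ll\mu$ on $B(x,r)$ of mass at most $1$, such that
\[
\nm{\Phi_r-\delta}_\infty\le2r,\qquad \Lip(\Phi_r)\le C/\kappa,\qquad \limsup_{r\to0}\int\gamma_r\dd\mu\le C\kappa\mu(K).
\]
Moreover, for $\mu$-a.e.\ $x$ we have $\int\nm{P(y)-P(x)}\dd\nu_{x,r}(y)\le\gamma_r(x)$ and
\begin{equation}\label{eq:rep}
\Big|\ip f{D\Phi_r(x)v}-\int d_Vf(y)P(y)v\dd\nu_{x,r}(y)\Big|\le\gamma_r(x)\nm v
\end{equation}
for all $v\in V(x)$ and all $f$ in the unit ball of $\Lip_0(X)$. In particular,
\begin{equation}\label{eq:tang}
\nm{D\Phi_r(x)|_{V(x)}}\le1+2\gamma_r(x).
\end{equation}
\end{lem}

\begin{proof}
Fix a smooth $\rho\colon X\to[0,1]$ equal to $1$ on $B(0,\frac12)$ and supported in $B(0,1)$, and put $\rho_r(x)=\rho(x/r)$. Let $Z$ be a maximal $r/4$-separated subset of $K$. Set $a(x)=\int \exp(-\nm{x-y}/r)\dd\mu(y)$, and obtain $\tilde\mu$ from $\mu$ by adding an atom of mass $\kappa a(q)$ at each $q\in Z$. Put $w(x)=\int\rho_r(x-y)\dd\tilde\mu(y)$. The function $\log a$ is $1/r$-Lipschitz, so if $\dist(x,K)<r/4$ then
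\[
w(x)\ge\kappa a(x)/C,\qquad \mu(B(x,r))\le Ca(x),\qquad(\tilde\mu-\mu)(B(x,r))\le C\kappa a(x).
\]
For such $x$ define $\Phi(x)=w(x)^{-1}\int\rho_r(x-y)\delta(y)\dd\tilde\mu(y)$. Then $\nm{\Phi(x)-\delta(x)}\le r$ and
\begin{equation}\label{eq:der}
D\Phi(x)v=\frac1{w(x)}\int D\rho_r(x-y)v\;\big(\delta(y)-\Phi(x)\big)\dd\tilde\mu(y),
\end{equation}
so $\nm{D\Phi}\le C/\kappa$. Define $\Phi_r$ in the same way, with $\delta(y)$ replaced by a finitely-valued Borel map $K\to\free M$ within $r^2$ of it. Then $\nm{\Phi_r-\Phi}\le r^2$ and $\nm{D\Phi_r-D\Phi}\le Cr/\kappa$. The Lipschitz bound follows from the derivative bound for points less than $r/8$ apart, and from $\nm{\Phi_r-\delta}\le2r$ for other points.

By Theorem \ref{thm:AM}(d) there are measures $S_v\perp\mu$, linear in $v\in X$, such that $T_v=P(\cdot)v\,\mu+S_v$ has divergence zero. Let $S$ be the sum of the $|S_v|$ over a basis of unit vectors. By Besicovitch's differentiation theorem,
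\[
\beta_r(x):=\frac{1}{\mu(B(x,r))}\Big(S(B(x,r))+\int_{B(x,r)}\nm{P(y)-P(x)}\dd\mu(y)\Big)\to0
\]
for $\mu$-a.e.\ $x$. Put $\nu_{x,r}=w(x)^{-1}\rho_r(x-\cdot)\mu$ and take a unit vector $v\in V(x)$. In \eqref{eq:der}, replacing $\tilde\mu$ by $\mu$ costs at most $C\kappa a(x)/w(x)$. Replacing $v$ by $P(y)v$ then costs at most $C\beta_r(x)/\kappa$. Now apply Theorem \ref{thm:AM}(c) to $T_v$ and the $C$-Lipschitz function
\[
g(y)=\rho_r(x-y)\big(f(y)-\ip f{\Phi(x)}\big).
\]
This turns the resulting expression, paired with $f$, into the integral in \eqref{eq:rep}, with a further error of at most $C\beta_r(x)/\kappa$. Both terms on the left of \eqref{eq:rep} are bounded by $C/\kappa$, so we may take
\[
\gamma_r=C\kappa\, a/w+C\kappa^{-1}\min(1,r+\beta_r).
\]
The integral of the second term tends to $0$. For the first, $w(x)\ge\mu(B(x,r/2))$, and $\int_Q\mu(B(x,r/2))^{-1}\dd\mu(x)\le1$ for every Borel set $Q$ of diameter at most $r/2$. Summing over a grid of such sets and using Fubini's theorem gives $\int a/w\dd\mu\le C\mu(K)$.
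\end{proof}

Derivatives transverse to $V(x)$ can be prescribed freely. The next lemma is a vector-valued variant of results in \cite{AM} and \cite{DM}.

\begin{lem}\label{lem:width}
Let $E$ be a finite-dimensional normed space, and let $\omega\colon X\to\mathcal L=\mathcal L(X,E)$ be Borel, with $\nm\omega_\infty<A$ and $\omega(x)|_{V(x)}=0$ for $\mu$-a.e.\ $x$. For every $\eta>0$ there is $h\in C_c^\infty(X,E)$ such that
\[
\nm h_\infty<\eta,\qquad\nm{Dh}_\infty<A,\qquad\int\nm{Dh-\omega}\dd\mu<\eta.
\]
\end{lem}

\begin{proof}
Otherwise the subspace $\{(h,Dh,Dh)\}$ of $C_0(X,E)\times C_0(X,\mathcal L)\times L^1(\mu,\mathcal L)$ misses the open convex set described by these three inequalities. So there is a non-zero functional $(\sigma,S,\tau)$ that vanishes on the subspace and satisfies
\[
\int\ip\tau\omega\dd\mu\ge\eta\nm\sigma+A\nm S+\eta\nm\tau_\infty.
\]
The $X\otimes E^*$-valued measure $S+\tau\mu$ has divergence $\sigma$. By Theorem \ref{thm:AM}(c), $\tau+\mathrm dS/\mathrm d\mu$ lies in $V(x)\otimes E^*$ a.e., and so is annihilated by $\omega$. Hence the left side is at most $\nm\omega_\infty\nm S$. This forces $(\sigma,S,\tau)=0$, a contradiction.
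\end{proof}

The remaining results of this section serve to flatten $M$ near a set on which it has a tangent plane. The underlying phenomenon is related to Bouchitt\'e's vanishing mass conjecture, recently proved in \cite{GR}, and the determinant estimate below is a planar form of compensated integrability \cite{serre}. We give direct proofs.

In the next two results, $W$ is a normed plane with an Auerbach basis $e_1,e_2$, and $|\cdot|$ is area in these coordinates. A \emph{norming pair} is a pair of unit vectors $v\in W$, $v^*\in W^*$ with $v^*(v)=1$.

\begin{lem}\label{lem:field}
Let $U\subseteq W$ be bounded and open, and let $F\subseteq U$ be compact and non-empty. There is a smooth Lipschitz field $b\colon W\to W$ such that $\nm b_\infty\le2|U|^{1/2}$, $\dv b\ge1$ near $F$, and $v^*(Db(z)v)\ge0$ for all $z$ and all norming pairs.
\end{lem}

\begin{proof}
Consider the convex set of operator fields
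\[
A(z)=\theta(z)\id+\sum_{i=1}^m\lambda_i(z)\,v_i^*(\cdot)v_i,
\]
where $(v_i,v_i^*)$ are norming pairs, $\lambda_i\in C_c^\infty(W)$ and $\theta\in C_c^\infty(U)$ are non-negative, and $\int\theta=1$. Let $a=Ae_1$ and $a'=Ae_2$. Expanding the determinant, we get
\[
\det A=\theta^2+\theta\sum_i\lambda_i+\sum_{i<j}\lambda_i\lambda_j\big(1-v_i^*(v_j)v_j^*(v_i)\big)\ge\theta^2.
\]
If $v=\alpha_1e_1+\alpha_2e_2$ belongs to a norming pair, then $|\alpha_2|\le1$, so $\alpha_1v^*(e_1)=1-\alpha_2v^*(e_2)\ge0$. Therefore $a_1\ge0$, and likewise $a_2'\ge0$.

Let $Q$ and $c$ be the primitives of $a_1$ and $\dv a$ in the variable $z_2$, taken from $-\infty$. Let $Q'$ and $c'$ be the primitives of $a_2'$ and $\dv a'$ in the variable $z_1$. Since $a_1\ge0$, the function $Q$ is bounded by the flux of $a$ through a whole line, so $|Q|\le\nm{\dv a}_1$. Likewise $|Q'|\le\nm{\dv a'}_1$. We have $a=(\partial_2Q,\,c-\partial_1Q)$ and $a'=(c'-\partial_2Q',\,\partial_1Q')$. The product of an unprimed and a primed function has compact support, so integration by parts gives
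\[
\int\det A=-\int\big(cc'+Q'\dv a+Q\dv a'\big)\le3\nm{\dv a}_1\nm{\dv a'}_1.
\]
Consequently $1\le|U|^{1/2}\nm\theta_2\le|U|^{1/2}(\nm{\dv a}_1+\nm{\dv a'}_1)$.

By the Hahn--Banach theorem, there is a field $b$ with $|b_1|,|b_2|\le|U|^{1/2}$ such that $-\int(b_1\dv a+b_2\dv a')\ge1$ for all $A$ as above. In the sense of distributions, the left side is $\int\tr(A\,Db)$. Taking $\lambda_i=0$ gives $\dv b\ge1$ in $U$. Taking arbitrarily large multiples of one $\lambda_i$ gives $v^*(Db\,v)\ge0$. It remains to mollify $b$.
\end{proof}

\begin{prop}\label{prop:collapse}
For every bounded open $G\subseteq W$ there is a $1$-Lipschitz map $\pi\colon W\to W$ with $\nm{\pi-\id}_\infty\le20|G|^{1/2}$ and $\det D\pi=0$ a.e.\ in $G$.
\end{prop}

\begin{proof}
Among the $1$-Lipschitz maps with $\det D\pi\ge0$ a.e., minimise
\[
J(\pi)=\nm{\pi-\id}_\infty+20\,m(\pi)^{1/2},\qquad m(\pi)=\int_G\det D\pi.
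\]
A minimiser $\pi$ exists by the Arzel\`a--Ascoli theorem and the weak$^*$ continuity of Jacobians. As $J(\pi)\le J(\id)=20|G|^{1/2}$, it suffices to prove that $m=m(\pi)$ is zero.

Suppose not, and choose a compact $F\subseteq G$ with $\int_F\det D\pi>m/2$. By the area formula $|\pi(F)|\le m$. Apply Lemma \ref{lem:field} to $\pi(F)$ and a neighbourhood of area at most $2m$, and let $\phi_t$ be the flow of $-b$. Then $\nm{\phi_t-\id}_\infty\le3t\sqrt m$. The condition on norming pairs says that distances do not increase along the flow. So for $t>0$ the map $\phi_t$ is $1$-Lipschitz and $0<\det D\phi_t\le1$. For small $t$ we also have $\det D\phi_t\le \exp(-t)$ on $\pi(F)$. Hence $m(\phi_t\circ\pi)\le m(1-t/2+o(t))$, and
\[
J(\phi_t\circ\pi)\le J(\pi)+3t\sqrt m-5t\sqrt m+o(t).
\]
This contradicts minimality.
\end{proof}

\begin{lem}\label{lem:flat}
Let $W\subseteq X$ be a plane, let $F\subseteq W$ be compact and non-empty, and put $d=\dist(\cdot,F)$. Given $0<\epsilon\le\frac1{16}$ and $\eta>0$, there are $t>0$ and a $(1+C\sqrt\epsilon)$-Lipschitz map
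\[
q\colon\{z+w:z\in W,\ w\in W^\perp,\ d(z)<t,\ \nm w\le\epsilon d(z)\}\to W
\]
such that $\nm{q-\id}\le\eta$ on $F$.
\end{lem}

\begin{proof}
The area of $G=\{z\in W:0<d(z)<3t\}$ tends to $0$ with $t$. So for small $t$, Proposition \ref{prop:collapse} gives a map $\pi$ with $\nm{\pi-\id}_\infty\le\eta$. For a.e.\ $z\in G$, the operator $D\pi(z)$ has rank and norm at most $1$. By the Hahn--Banach theorem it has an extension $A(z)\colon X\to W$ of norm at most $1$, which we choose measurably. Let $\pi_s$ and $A_s$ be the mollifications of $\pi$ and $A$ on $W$ over balls of radius $s$. Put $q=\pi$ on $F$ and
\[
q(z+w)=\pi_s(z)+A_s(z)w,\qquad s=\sqrt\epsilon\,d(z),
\]
whenever $0<d(z)<2t$ and $\nm w<2\epsilon d(z)$. In this region
\[
D\pi_s=A_s|_W,\qquad\nm{\partial_s\pi_s}\le C,\qquad\nm{\partial_sA_s}+\nm{DA_s}\le C/s.
\]
Also $\nm w\le2\sqrt\epsilon\,s$, and $s$ is a $\sqrt\epsilon$-Lipschitz function of $z$. Thus $\nm{Dq-A_s(z)}\le C\sqrt\epsilon$ a.e.\ there.

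Take points $z+w$ and $\tilde z+\tilde w$ of the set in the statement, with $d(\tilde z)\le d(z)$. If $\nm{z-\tilde z}<d(z)/2$, the segment joining them stays in the above region, and the Lipschitz estimate follows. Otherwise $\nm w,\nm{\tilde w}\le2\epsilon\nm{z-\tilde z}$, and the values of $q$ at the two points are within $4\sqrt\epsilon\nm{z-\tilde z}$ of $\pi(z)$ and $\pi(\tilde z)$. The estimate then follows from $\Lip(\pi)\le1$.
\end{proof}

\section{Proof of the positive results}\label{sec:pos}

For a Lipschitz map $\Phi$ on a relatively open subset of $K$, let $\lip\Phi(x)$ be the limit, as $t\to0$, of the Lipschitz constant of $\Phi$ on $K\cap B(x,t)$. Call a sequence of finite-rank maps $\Phi_n$ into $\free M$ \emph{admissible} if $\sup_n\Lip(\Phi_n)<\infty$ and $\Phi_n\to\delta$ uniformly. Given a positive measure $\mu$ on $K$, call a compact set $F\subseteq K$ \emph{$\epsilon$-good} if some admissible sequence, defined on a fixed neighbourhood of $F$ in $K$, satisfies
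\[
\limsup_{n}\int_F\lip\Phi_n\dd\mu\le(1+\epsilon)\mu(F).
\]

\begin{prop}\label{prop:crit}
Suppose that for all $K$, $\mu$ and $\epsilon>0$, every Borel set of positive measure contains an $\epsilon$-good set of positive measure. Then $\free M$ has the MAP.
\end{prop}

\begin{proof}
Fix $K$, $\mu$ and $0<\epsilon<1$. By exhaustion, there are disjoint $\epsilon$-good sets $F_1,\dots,F_m$ that cover $K$ up to measure $\epsilon$. Let $(\Phi_{j,n})_n$ be the corresponding sequences. Lemma \ref{lem:smooth} with $\kappa=1$ provides an admissible sequence $(\Phi_{0,n})$ of $C$-Lipschitz maps on $K$. Take Lipschitz functions $\chi_j\colon K\to[0,1]$, equal to $1$ on $F_j$, with disjoint supports inside the domains of the $\Phi_{j,n}$. Choose these supports so small that $\sum_j\mu(\supp\chi_j\setminus F_j)\sup_n\Lip(\Phi_{j,n})\le\epsilon$. Then
\[
\Phi_n=\Phi_{0,n}+\sum_j\chi_j(\Phi_{j,n}-\Phi_{0,n})
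\]
is admissible on $K$, and $\lip\Phi_n\le\sum_j\chi_j\lip\Phi_{j,n}+C(1-\sum_j\chi_j)+o(1)$ uniformly. Hence
\begin{equation}\label{eq:glue}
\limsup_n\int\lip\Phi_n\dd\mu\le(1+\epsilon)\mu(K)+C\epsilon.
\end{equation}

Given $\eta>0$, let $\mathcal C$ be the convex set of finite-rank Lipschitz maps $\Phi\colon K\to\free M$ with $\nm{\Phi-\delta}_\infty\le\eta$. Put $s_\Phi(x,y)=\nm{\Phi(x)-\Phi(y)}/\nm{x-y}$ for $x\ne y$, and $s_\Phi(x,x)=\lip\Phi(x)$. This function is upper semicontinuous on $K^2$, depends convexly on $\Phi$, and has maximum $\Lip(\Phi)$. By Ky Fan's minimax theorem \cite{fan},
\[
\inf_{\Phi\in\mathcal C}\Lip(\Phi)=\sup_\nu\inf_{\Phi\in\mathcal C}\int s_\Phi\dd\nu,
\]
where $\nu$ ranges over the probability measures on $K^2$. Given $\nu$, apply \eqref{eq:glue} to its restriction to the diagonal. Off the diagonal, $s_{\Phi_n}\to1$ boundedly. So the right side is at most $1$, and some $\Phi\in\mathcal C$ has $\Lip(\Phi)\le1+\eta$.

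We finish with the logarithmic cut-off used in \cite{GK,ST}. Take $R>1$, $K=M\cap B(0,R^2)$ and $\eta=1/R$. Let $\chi(t)$ be $2-\log t/\log R$ truncated to $[0,1]$, with $\chi(0)=1$. The map $x\mapsto\chi(\nm x)\delta(x)$ from $M$ to $\free K$ is $(1+1/\log R)$-Lipschitz. Compose its linearisation with that of $\Phi-\Phi(0)$. As $R\to\infty$, we get finite-rank operators on $\free M$ whose norms have upper limit at most $1$, and which converge to the identity at every $\delta(x)$. After normalisation, they witness the MAP.
\end{proof}

Let $\Tan(M,x)$ be the set of limits of sequences $(y_n-x)/\nm{y_n-x}$, where $y_n\in M\setminus\{x\}$ and $y_n\to x$.

\begin{thm}\label{thm:types}
Suppose that, for every compactly supported positive measure $\mu$ on $M$, $\mu$-almost every $x$ is of one of the following types:
\begin{enumerate}
\item[(I)] $V(x)$ is the range of a projection on $X$ of norm at most $1$;
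\item[(II)] $V(x)$ is a hyperplane that does not contain $\Tan(M,x)$;
\item[(III)] $V(x)$ is two-dimensional and contains $\Tan(M,x)$;
\item[(IV)] $M$ is a $C^1$-submanifold near $x$.
\end{enumerate}
Then $\free M$ has the MAP.
\end{thm}

\begin{proof}
We verify the hypothesis of Proposition \ref{prop:crit}. Each type defines a Borel set, so we may start from a compact set $F$ of positive measure whose points share a type. We may shrink $F$ as long as its measure stays positive. By Theorem \ref{thm:AM}(b), we may then replace $\mu$ by $\mu|_F$. Let $\Phi_r$ and $\gamma_r$ be given by Lemma \ref{lem:smooth}.

\emph{Types (I) and (II).} We claim that, after shrinking $F$, there are a constant $C_F$ independent of $\kappa$, and positive numbers $\alpha_r\to0$, with the following property. For a.e.\ $x$, the operator $D\Phi_r(x)|_{V(x)}$ has an extension $L\colon X\to\free M$ with
\begin{equation}\label{eq:ext}
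\nm L<1+C_F(\gamma_r(x)+\alpha_r).
\end{equation}
For type (I) this follows from \eqref{eq:tang}.

For type (II), select measurably $u(y)\in\Tan(M,y)\setminus V(y)$. By Lusin's theorem, we may assume that $u$ is continuous on $F$ and that $\dist(u(y),V(y))$ is bounded away from $0$. Choose Borel maps $y_n\colon F\to M$ such that $0<t_n(y):=\nm{y_n(y)-y}\to0$ and $(y_n(y)-y)/t_n(y)\to u(y)$. Let $L_n$ be the extension of $D\Phi_r(x)|_{V(x)}$ given by
\[
L_nu(x)=\int\frac{\delta(y_n(y))-\delta(y)}{t_n(y)}\dd\nu_{x,r}(y).
\]
Let $v\in V(x)$, and let $f$ be in the unit ball of $\Lip_0(X)$. Compare the values of $f$ at $y_n(y)$ and at $y-t_n(y)P(y)v$. Theorem \ref{thm:AM}(a) shows that, for a.e.\ $y$,
\[
\limsup_n\Big|\frac{f(y_n(y))-f(y)}{t_n(y)}+d_Vf(y)P(y)v\Big|\le\nm{u(y)+P(y)v}.
\]
By Fatou's lemma and \eqref{eq:rep},
\[
\limsup_n|\ip f{L_n(u(x)+v)}|\le\nm{u(x)+v}+\alpha_r+2\gamma_r(x)\nm v,
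\]
where $\alpha_r$ bounds the oscillation of $u$ at distance $r$. Now $1+\nm v\le C_F\nm{u(x)+v}$. Using \eqref{eq:tang} for vectors in $V(x)$, and enlarging $C_F$, we obtain a number $c$ smaller than the right side of \eqref{eq:ext} such that
\[
\limsup_n|\ip f{L_nw}|\le c\nm f\nm w\qquad(w\in X,\ f\in\Lip_0(M)).
\]
The dual of $\mathcal L(X,\free M)$ is $X\otimes_\pi\Lip_0(M)$. So no functional of norm one exceeds $c$ in the upper limit along $(L_n)$. By the Hahn--Banach theorem, some convex combination of the $L_n$ satisfies \eqref{eq:ext}. This proves the claim.

Every extension has the form $D\Phi_r(x)P(x)+\Xi(\id-P(x))$, with $\Xi$ in the separable space $\mathcal L(X,\free M)$. Hence, off a set of measure less than $r$, we can choose extensions $L_x$ satisfying \eqref{eq:ext} by means of a finitely-valued Borel function $x\mapsto\Xi_x$. On the exceptional set, and wherever $\nm{L_x}>\nm{D\Phi_r(x)}$, take $L_x=D\Phi_r(x)$ instead. Apply Lemma \ref{lem:width} to $\omega(x)=L_x-D\Phi_r(x)$, with $A=C/\kappa$ and $\eta=r$, to get $h_r$. The maps $\Psi_r=\Phi_r+h_r$ are admissible as $r\to0$, and
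\[
\limsup_{r\to0}\int\lip\Psi_r\dd\mu\le\limsup_{r\to0}\int\nm{D\Psi_r}\dd\mu\le(1+CC_F\kappa)\mu(F).
\]
As $\kappa$ is arbitrary, $F$ is $\epsilon$-good for every $\epsilon>0$.

\emph{Type (III).} Let $\epsilon$ be small. After shrinking $F$, there is a plane $W$, with orthogonal projection $y\mapsto y'$, such that $P(x)$ is within $\epsilon$ of this projection for all $x\in F$. Write $y''=y-y'$. Shrinking again, we find $\varrho\geq2\operatorname{diam}F$, $\varrho>0$, such that
\[
\nm{y''-x''}\le C\epsilon\nm{y'-x'}\qquad(x\in F,\ y\in K,\ \nm{y-x}<\varrho).
\]
So $F$ lies on the graph of a $C\epsilon$-Lipschitz map $\varphi\colon W\to W^\perp$. If $F'$ is the projection of $F$, then $\nm{y''-\varphi(y')}\le C\epsilon\dist(y',F')$ for $y\in K$ near $F$. Take $q$ from Lemma \ref{lem:flat}, applied to $F'$, $C\epsilon$ and a given $\eta$, and put
\[
q_\eta(y)=q(y-\varphi(y'))+\varphi(y')
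\]
on a neighbourhood of $F$ in $K$. On this neighbourhood
\begin{equation}\label{eq:split}
q_\eta(y)-q_\eta(\tilde y)=v+b,\quad v\in W,\quad\nm v\le(1+C\sqrt\epsilon)\nm{y-\tilde y},\quad\nm b\le C\epsilon\nm{y-\tilde y}.
\end{equation}
Shrink the neighbourhood so that $\nm{q_\eta-\id}\le2\eta$ on it. Extending and truncating the coordinates of $q_\eta-\id$, we extend $q_\eta$ to $K$ with $\Lip(q_\eta)\le C$ and $\nm{q_\eta-\id}_\infty\le C\eta$.

Now take $\kappa=\epsilon$ and apply Lemma \ref{lem:width} to $\omega(x)=D\Phi_r(x)(P(x)-\id)$. This yields smooth admissible maps $\Psi_r$ with $\int\nm{D\Psi_r-D\Phi_rP}\dd\mu<r$. By \eqref{eq:tang},
\[
\limsup_{r\to0}\int\nm{D\Psi_r|_W}\dd\mu\le(1+C\epsilon)\mu(F),\qquad\limsup_{r\to0}\int\nm{D\Psi_r}\dd\mu\le C\mu(F).
\]
By \eqref{eq:split}, for $x\in F$ and small $\eta$,
\[
\lip(\Psi_r\circ q_\eta)(x)\le(1+C\sqrt\epsilon)\nm{D\Psi_r(q_\eta(x))|_W}+C\epsilon\nm{D\Psi_r(q_\eta(x))}.
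\]
If $\eta=\eta(r)$ tends to $0$ fast enough, the maps $\Psi_r\circ q_\eta$ are admissible and show that $F$ is $C\sqrt\epsilon$-good.

\emph{Type (IV).} After shrinking $F$, there is a homeomorphism $g$ from an open ball in a subspace of $X$ onto a neighbourhood of $F$ in $M$, such that $g$ and $g^{-1}$ are $(1+\epsilon)$-Lipschitz. Approximate $\delta\circ g$ within $n^{-2}$ by a finitely-valued Borel map, mollify it at scale $1/n$, and compose with $g^{-1}$. Near $F$, this gives an admissible sequence with Lipschitz constants at most $(1+\epsilon)^2+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, (3)$\Rightarrow$(1)]
Taking closures and translating do not change $\free M$, so we may assume that $M$ is closed and contains $0$. If $X$ is Euclidean, every point is of type (I). In any $X$, a point is of type (I) if $\dim V(x)\le1$ or $V(x)=X$. When $\dim X\le3$, the only other possibility is $\dim V(x)=2$ and $\dim X=3$, and then $x$ is of type (II) or (III).
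\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sing}]
Fix $\mu$, and let $S$ be the closed $\mathcal H^2$-null set of points that have neither kind of neighbourhood. For a coordinate projection $\pi\colon X\to\R^2$, let $\nu$ be the image under $\pi$ of the restriction of $\mu$ to $\{x\in S:\pi(V(x))=\R^2\}$. Applying Theorem \ref{thm:AM}(a) to $f\circ\pi$, we see that every Lipschitz function $f$ on $\R^2$ is differentiable $\nu$-a.e. By \cite[Theorem 1.14]{DPR}, a measure with this property is absolutely continuous. But $\nu$ is carried by the null set $\pi(S)$, so $\nu=0$. Hence $\dim V(x)\le1$ for a.e.\ $x\in S$, and these points are of type (I).

Next, let $g\colon X\to\R^2$ be Lipschitz, and bi-Lipschitz on a relatively open set $U\subseteq M$. For a.e.\ $x\in U$, both $g$ and $\dist(\cdot,M)$ are differentiable along $V(x)$, and the latter has derivative zero. So for $v\in V(x)$ there are points $y_v\in M$ with $y_v=x+v+o(\nm v)$, and
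\[
g(y_v)=g(x)+d_Vg(x)v+o(\nm v).
\]
It follows that $d_Vg(x)$ is injective. If $\dim V(x)\le1$, then $x$ is of type (I). Otherwise $d_Vg(x)$ is bijective. Given $y\in M$ near $x$, choose $v$ with $d_Vg(x)v=g(y)-g(x)$. Then $g(y)-g(y_v)=o(\nm v)$, so $y=x+v+o(\nm v)$, and $x$ is of type (III). Countably many such sets $U$ cover all points outside $S$ that are not of type (IV), so Theorem \ref{thm:types} applies.
\end{proof}

\section{Proof of the negative results}\label{sec:neg}

Our set will be a sequence of slightly corrugated squares converging to a flat one. A finite-rank operator essentially takes its values over finitely many of the squares. We arrange that it cannot imitate the corrugation of a later square without increasing some distances. Three preparatory results are needed. The first contains all the information about the norm that we use.

\begin{lem}\label{lem:geom}
Let $Y$ be a three-dimensional non-Euclidean normed space. There are a plane $V\subseteq Y$, a vector $e\notin V$, unit vectors $v_1,v_2,v_3\in V$ with $v_1,v_2$ independent, and a basis $x_1^*,x_2^*,x_3^*$ of $Y^*$ with $\nm{x_i^*}=x_i^*(v_i)=1$, such that
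\begin{equation}\label{eq:source}
\nm{v_i+te}=1+t\,x_i^*(e)+o(t)\qquad(i=1,2,3)
\end{equation}
and, for $i=1,2$ and $p,\psi\in V^*$,
\begin{equation}\label{eq:target}
N_i(p,\psi):=\sup_{v\in V\setminus\{0\}}\frac{|x_i^*(v+p(v)e)+\psi(v)|}{\nm{v+p(v)e}}=1+\psi(v_i)+o(\nm p+\nm\psi).
\end{equation}
\end{lem}

\begin{proof}
By Kakutani's theorem \cite{kakutani}, some plane in $Y$ is not $1$-complemented. By compactness, such planes form an open set. For a unit vector $v$, let $\partial\nm v$ be the set of unit functionals that take the value $1$ at $v$. Only countably many of these faces of the dual ball are two-dimensional. The function $(V',w)\mapsto\nm w$ is locally Lipschitz on the manifold of pairs consisting of a plane $V'$ and a functional $w$ on $V'$. By the theorems of Rademacher and Fubini, we can therefore fix a plane $V$, not $1$-complemented, such that:
\begin{enumerate}
\item[(a)] $\dim\partial\nm v\le1$ for all unit vectors $v\in V$;
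\item[(b)] the norm of $Y$ is differentiable at almost every point of $V$;
\item[(c)] the above function is differentiable at $(V,w)$ for almost every $w\in V^*$.
\end{enumerate}

Take unit functionals $w_1,w_2$ as in (c). Let $v_i\in V$ be the derivative of the norm of $V^*$ at $w_i$, so that $\nm{v_i}=w_i(v_i)=1$. Choosing $w_2$ with $|w_2(v_1)|<1$ makes both pairs $v_1,v_2$ and $w_1,w_2$ independent. Let $x_i^*$ be a norm-one extension of $w_i$.

For any $e\notin V$, the function $N_i$ is differentiable at $(0,0)$ by (c). Since $N_i(p,0)\le1=N_i(0,0)$ and $N_i(0,\psi)=\nm{w_i+\psi}$, we obtain \eqref{eq:target}. It follows that $x_i^*$ is the only norm-one extension of $w_i$. Indeed, if another one takes the value $x_i^*(e)+t$ at $e$, then $N_i(p,tp)\le1$ for all $p$, which forces $t=0$.

By this uniqueness and (a), $\partial\nm{v_i}\subseteq x_i^*+\R y_i^*$ for some $y_i^*$ with $V\cap\ker y_i^*=\R v_i$. Choose $e\neq0$ in $\ker y_1^*\cap\ker y_2^*$. Then $e\notin V$, and all members of $\partial\nm{v_i}$ agree at $e$. This gives \eqref{eq:source} for $i=1,2$.

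Finally, let $\tilde e$ span $\ker x_1^*\cap\ker x_2^*$, so that $\tilde e\notin V$. Suppose that the derivative of the norm annihilates $\tilde e$ at every point as in (b). By convexity and density, $\nm{v+t\tilde e}\ge\nm v$ for all $v\in V$ and $t\in\R$, so $V$ is $1$-complemented. This is false. So there is a unit vector $v_3\in V$ at which the norm has a derivative $x_3^*$ with $x_3^*(\tilde e)\ne0$.
\end{proof}

Identify $V$ with $\R^2$ through the basis $v_1,v_2$. For functions of $(z,z')\in V\times V$, we write $\partial_i$ and $\partial_i'$ for the derivatives in the direction $v_i$ with respect to $z$ and $z'$. A function on $V$ is \emph{$p$-periodic} if it is invariant under $p\mathbb Z^2$.

The next lemma produces infinitely many patterns with finitely many colours, using an iterated Reed--Solomon code. In its statement and proof, $C$ is absolute and $|\cdot|$ is the Euclidean norm in coordinates.

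\begin{lem}\label{lem:pattern}
For every $\epsilon>0$ there are positive integers $m$ and $p_n$, and $p_n$-periodic functions $c_n\colon V\to\{1,\dots,m\}$, $n\ge1$, constant on the squares of the unit grid, with the following property. For $k<n$ there is a smooth function $H(z,z')$, $p_n$-periodic in $z$, such that $|DH|\le Cp_k$, $|D^2H|\le C$ and
\[
\max\big(\partial_1'\partial_2H,\,-\partial_2'\partial_1H\big)\le\epsilon-\mathbf 1_{\{c_n(z)=c_k(z')\}}.
\]
\end{lem}

\begin{proof}
Let $q_0$ be a large power of $4$, and put $q_{j+1}=q_j^2$, $p_0=1$ and $p_{j+1}=p_j\sqrt{q_j}$. A \emph{$j$-square} is a half-open square of the grid $p_j\mathbb Z^2$. Each $(j+1)$-square consists of $q_j$ $j$-squares. We index these by the elements $t$ of the field $\mathbb F_{q_j}$, in the same way in every $(j+1)$-square. The \emph{$j$-labels} are the elements of $\mathbb F_{q_j}^2$ and one further symbol $*$. As $q_{j+1}^2+1\le q_j^5$, we can assign distinct polynomials over $\mathbb F_{q_j}$, of degree at most $4$, to the $(j+1)$-labels. A $(j+1)$-square whose label has polynomial $g$ passes the label $(t,g(t))$ to its $t$-th subsquare. The $n$-th pattern is obtained by labelling every $n$-square $*$ and descending. Let $c_n(z)$ be the label of the $0$-square containing $z$, where these labels are numbered from $1$ to $m=q_0^2$.

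Fix $k<n$. For $j\le k$, a \emph{$j$-cube} is a product $Q\times Q'$ of $j$-squares. It is \emph{matched} if the label of $Q$ in the $n$-th pattern equals the label of $Q'$ in the $k$-th pattern. No $k$-cube is matched. An unmatched $(j+1)$-cube contains at most four matched $j$-cubes, because two distinct polynomials of degree at most $4$ agree at no more than four points. Call a matched $j$-cube \emph{maximal} if the $(j+1)$-cube containing it is unmatched. The maximal cubes cover the set $\{c_n(z)=c_k(z')\}$.

Fix a smooth $\vartheta\colon\R\to[0,1]$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For a maximal $j$-cube $B$ with centre $Z_B\in\R^4$, put
\[
\chi_B(Z)=\vartheta\left(\frac{\log(|Z-Z_B|/p_j)}{\log(p_{j+1}/(2p_j))}\right).
\]
This function equals $1$ when $|Z-Z_B|\le p_j$, in particular on $B$. It vanishes when $|Z-Z_B|\ge p_{j+1}/2$, and
\[
|Z-Z_B|\,|D\chi_B|+|Z-Z_B|^2|D^2\chi_B|\le\epsilon_j:=C/\log q_j.
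\]
Note that $\sum_j\epsilon_j\le 2C/\log q_0$; we assume that $64\sum_j\epsilon_j\le1$. An open ball of radius $p_{j+1}/2$ meets at most sixteen $(j+1)$-cubes. So at each point, at most $64$ of the functions $\chi_B$ of level $j$ are non-zero.

We select some maximal cubes, working down from $j=k-1$ to $j=0$. Let $S_j$ be the sum of the $\chi_B$ over the selected cubes of level greater than $j$. Select a maximal $j$-cube if $S_j<1$ somewhere on it. The total sum $S=S_{-1}$ is then at least $1$ on every maximal cube. Moreover,
\[
|DS_j|\le64\sum_{l>j}\epsilon_l/p_l\le1/p_{j+1},
\]
so $S_j\le2$ on the support of $\chi_B$ for each selected $j$-cube $B$. Considering the lowest level that contributes at a given point, we get $0\le S\le66$.

Let $\omega(z,z')=z_1z_2'-z_2z_1'$, and put $H(Z)=\sum\chi_B(Z)\,\omega(Z-Z_B)$, summed over the selected cubes. The construction respects the periods. Also
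\[
|DH|\le C\sum_{j<k}p_{j+1}\le Cp_k,\qquad|D^2H-S\,D^2\omega|\le C\sum_j\epsilon_j.
\]
Since $\partial_1'\partial_2\omega=-\partial_2'\partial_1\omega=-1$, the lemma follows when $q_0$ is large enough.
\end{proof}

We now replace each colour by a wave. The resulting functions $u_n$ will be the corrugations.

\begin{prop}\label{prop:waves}
There are a constant $A$, positive integers $p_n$, and smooth $p_n$-periodic functions $u_n$, $j_n$, $g_{n,1}$, $g_{n,2}$, $g_{n,3}$ on $V$ with the following properties.
\begin{enumerate}
\item $|u_n|,|Du_n|,|g_{n,i}|\le A$. Each $g_{n,i}$ has mean zero and satisfies $\partial_ig_{n,i}=j_n$. The mean of $j_nu_n$ is at least $\frac14$.
\item For $k<n$ there are smooth functions $\phi_i=\phi_i^{n,k}(z,z')$, $i=1,2$, which are $p_n$-periodic and of mean zero in $z$, such that
\[
\partial_1\phi_1+\partial_2\phi_2=-j_n(z)u_k(z'),\quad|\phi_i|\le Ap_k,\quad|D_{z'}\phi_i|\le A,\quad\partial_i'\phi_i\le\tfrac1{16}.
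\]
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:pattern} with $\epsilon=\frac1{128}$. Choose $R\ge128$ such that none of the functionals $\xi_a(z)=R^{-a}z_1+R^az_2$, $1\le a\le m$, vanishes at $v_3$. Fix $\beta\in C_c^\infty((0,1)^2)$ with $0\le\beta\le1$ and $\int\beta^2>\frac12$. For large $t$, put
\[
u^a=\frac{\beta\sin(t\xi_a)}t,\qquad f^a=\frac{\beta\cos(t\xi_a)}{t^2\xi_a(v_3)},
\]
\[
g^a_1=\partial_2\partial_3f^a,\quad g^a_2=\partial_1\partial_3f^a,\quad g^a_3=\partial_1\partial_2f^a,\quad j^a=\partial_1\partial_2\partial_3f^a.
\]
As $t\to\infty$, the dominant terms are those in which no derivative falls on $\beta$. In particular $\int j^au^a\to\frac12\int\beta^2$. So we can fix $t$ such that, for all $a$,
\[
\int j^au^a\ge\tfrac14,\qquad|g_1^a|,|\partial_2u^a|\le2R^a,\qquad|g_2^a|,|\partial_1u^a|\le2R^{-a}.
\]
On each unit square where $c_n=a$, let $u_n$, $j_n$ and $g_{n,i}$ be the translates of $u^a$, $j^a$ and $g_i^a$. This gives (1).

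For (2), write $a=c_n(z)$ and $b=c_k(z')$, and put
\[
\phi_1^0=-\mathbf 1_{\{a\le b\}}\,g_{n,1}(z)u_k(z'),\qquad\phi_2^0=-\mathbf 1_{\{a>b\}}\,g_{n,2}(z)u_k(z').
\]
These functions are smooth, because the factors vanish near the grid lines. They have mean zero in $z$, and $\partial_1\phi_1^0+\partial_2\phi_2^0=-j_n(z)u_k(z')$. Furthermore,
\[
|\partial_i'\phi_i^0|\le4R^{-|a-b|}\le\tfrac1{32}+4\cdot\mathbf 1_{\{a=b\}}.
\]
Therefore $\phi_1=\phi_1^0+4\partial_2H$ and $\phi_2=\phi_2^0-4\partial_1H$ have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, (2)$\Rightarrow$(3), and of Theorem \ref{thm:graph}]
Let $X$ be non-Euclidean, with $\dim X\ge4$. By the parallelogram law, $X$ has a non-Euclidean three-dimensional subspace $Y$. Apply Lemma \ref{lem:geom} to $Y$, and extend the $x_i^*$ to norm-one functionals on $X$. Choose scalars $\lambda_i$ such that $e^*=\sum_i\lambda_ix_i^*$ vanishes on $V$ and $e^*(e)=1$. Since $\dim X\ge4$, there is $e'\in\ker e^*\setminus V$, and necessarily $e'\notin Y$. In the setting of Theorem \ref{thm:graph}, we take $Y$ to be the given hyperplane and $\Pi$ a norm-one projection onto it. In that case we use the extensions $x_i^*\circ\Pi$ and choose $e'\in\ker\Pi$.

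\emph{The sets.} Fix $\tau>0$ with $\tau A\max_i|\lambda_i|\le\frac12$. Choose smooth functions $\theta_k\colon\R\to[0,1]$, $k\ge1$, supported in the disjoint intervals $(\frac34 2^{-k},\frac54 2^{-k})$, with $\theta_k(2^{-k})=1$ and $|\theta_k'|\le C2^k$. Let $\sigma>0$ be small. From now on, the constants $C$ and the terms $o(\sigma)$ may depend on the choices made so far, but they are uniform in all indices and points, and $C$ does not depend on $\sigma$. Put $\ell_k=\sigma4^{-k}/p_k$ and
\[
U(z,s)=\sum_{k\ge1}\theta_k(s)\,\ell_ku_k(z/\ell_k),\qquad y(z,s)=z+se'+\sigma U(z,s)e.
\]
Define
\[
M_0=\{y(z,s):z\in[0,1]^2,\ s\in\{0,\tfrac12,\tfrac14,\dots\}\},\qquad M_1=\{y(z,s):z\in V,\ s\in\R\}.
\]
The set $M_0$ is compact. The function $U$ is Lipschitz and smooth off $\{s=0\}$. It is also differentiable at $s=0$, because $|U|\le Cs^2$. So $M_1$ is a graph of the kind required in Theorem \ref{thm:graph}. Let $M$ be $M_0$ or, in the setting of that theorem, $M_1$. We show that $\free M$ fails the MAP.

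\emph{Test functions.} Fix $n$ and $z\in V$. Put $m_i(z)=1+\tau\lambda_ig_{n,i}(z/\ell_n)\in[\frac12,\frac32]$. Let $\psi_3=0$ and, for $i=1,2$,
\[
\psi_i(z;z',s)=\sum_{k<n}\theta_k(s)\,\ell_k\phi_i^{n,k}(z/\ell_n,z'/\ell_k).
\]
Define $G_i(z)\in\Lip_0(M)$, $i=1,2,3$, by
\[
G_i(z)(y)=m_i(z)x_i^*(y)+\sigma\tau\psi_i(z;z',s),\qquad y=y(z',s).
\]
As a function of $z$, this is $\ell_np_n$-periodic with mean $x_i^*(y)$. Since $e^*(y)=\sigma U(z',s)$, Proposition \ref{prop:waves} gives
\begin{equation}\label{eq:divfree}
\sum_{i=1}^3\partial_iG_i(z)(y)=0\qquad\text{whenever }\theta_k(s)=0\text{ for all }k\ge n.
\end{equation}
Clearly $\Lip(G_3(z))\le m_3(z)$. We claim that
\begin{equation}\label{eq:lipG}
\Lip(G_i(z))\le m_i(z)+\tfrac1{16}\sigma\tau+o(\sigma)\qquad(i=1,2).
\end{equation}

Take $y=y(z',s)$ and $\tilde y=y(\tilde z',\tilde s)$ in $M$. Suppose first that $s=\tilde s$, and put $v=z'-\tilde z'$. Let $p,\psi\in V^*$ be the averages of $D_{z'}U$ and $D_{z'}\psi_i$ over the segment from $\tilde z'$ to $z'$. Then $\nm p,\nm\psi\le C$ and $\psi(v_i)\le\frac1{16}$. Moreover $y-\tilde y=v+\sigma p(v)e$, so
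\[
|G_i(z)(y)-G_i(z)(\tilde y)|\le m_i\,N_i(\sigma p,\sigma\tau\psi/m_i)\,\nm{y-\tilde y}.
\]
By \eqref{eq:target}, this is the required bound.

Now suppose that $s\ne\tilde s$, and note that $|s-\tilde s|\le C\nm{y-\tilde y}$. If $M=M_0$, then $|s-\tilde s|\ge\frac12\max(s,\tilde s)$, while $|\psi_i(z;z',s)|\le C\sigma s$. So the difference quotient of $G_i(z)$ is at most $m_i+C\sigma^2$. If $M=M_1$, put $\hat y=y(\tilde z',s)$. We have $|\partial_sU|,|\partial_s\psi_i|\le C\sigma$, $\Pi e'=0$ and $x_i^*(e')=0$. Hence
\[
\nm{y-\hat y}\le\nm{\Pi(y-\tilde y)}+C\sigma^2|s-\tilde s|,\qquad|G_i(z)(\hat y)-G_i(z)(\tilde y)|\le C\sigma^2|s-\tilde s|.
\]
Applying the first case to $y$ and $\hat y$ completes the proof of \eqref{eq:lipG}.

\emph{The trace estimate.} Let $T$ be an operator on $\free M$ with range in the span $E$ of finitely many vectors $\delta(y)$. Define Lipschitz maps $\Phi_n\colon[0,1]^2\to E$ by $\Phi_n(z)=T\delta(y(z,2^{-n}))$. Fix $\chi\in C_c^\infty((0,1)^2)$ with $\chi\ge0$ and $\int\chi=1$. With $G_i$ corresponding to the index $n$, put
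\[
t_n=\sum_{i=1}^3\int\chi\,\ip{G_i}{\partial_i\Phi_n}\dd z.
\]
For large $n$, \eqref{eq:divfree} holds at all the points that generate $E$, so
\[
t_n=-\sum_i\int\partial_i\chi\,\ip{G_i}{\Phi_n}\dd z.
\]
As $n\to\infty$, the maps $\Phi_n$ converge uniformly to $T\circ\delta$ on $[0,1]^2$. The $E^*$-valued functions $G_i|_E$ are uniformly bounded and have periods tending to $0$, so they converge weak$^*$ to their means $x_i^*|_E$. Since $-\int\partial_i\chi\,x_i^*(z)\dd z=x_i^*(v_i)=1$, we obtain
\begin{equation}\label{eq:lower}
\lim_nt_n=-\sum_i\int\partial_i\chi\,\ip{x_i^*}{T\delta(z)}\dd z\ge3-C\sup_{z\in[0,1]^2}\nm{T\delta(z)-\delta(z)}.
\end{equation}

On the other hand, \eqref{eq:source} shows that for a.e.\ $z$,
\[
\nm{\partial_i\Phi_n(z)}\le\nm T\big(1+\sigma x_i^*(e)(\partial_iu_n)(z/\ell_n)+o(\sigma)\big).
\]
Combining this with the bounds on $\Lip(G_i(z))$, we get
\[
t_n\le\nm T\int\chi\Big(\sum_im_i+\tfrac18\sigma\tau+\sigma\sum_ix_i^*(e)\,m_i\,(\partial_iu_n)(z/\ell_n)+o(\sigma)\Big)\dd z.
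\]
The function in brackets is uniformly bounded, and its period tends to $0$. Each $m_i$ has mean $1$. Integration by parts shows that the mean of $m_i\,(\partial_iu_n)(z/\ell_n)$ is $-\tau\lambda_i$ times the mean of $j_nu_n$. Finally, $\sum_i\lambda_ix_i^*(e)=e^*(e)=1$. Therefore
\begin{equation}\label{eq:upper}
\lim_nt_n\le\nm T\big(3+\tfrac18\sigma\tau-\tfrac14\sigma\tau+o(\sigma)\big)\le\nm T\big(3-\tfrac1{16}\sigma\tau\big),
\end{equation}
provided that $\sigma$ was chosen small enough. This choice does not depend on $T$.

Every finite-rank operator on $\free M$ is a norm limit of operators $T$ as above. So \eqref{eq:lower} and \eqref{eq:upper} show that $\free M$ fails the $\lambda$-BAP for all $\lambda<(1-\sigma\tau/48)^{-1}$. In particular, it fails the MAP.
\end{proof}

Since (1)$\Rightarrow$(2) is trivial, Theorem \ref{thm:main} is proved.

\section{Open problems}\label{sec:open}

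Theorem \ref{thm:main} answers the question in \cite{ST} about unit spheres in dimension three, and in every dimension when distances are Euclidean. Theorem \ref{thm:sing} covers spheres that are $C^1$ off a closed $\mathcal H^2$-null set. We do not know the answer for an arbitrary unit sphere in a non-Euclidean space of dimension at least four. The graph in Theorem \ref{thm:graph} is not convex.

Let $\lambda_N$ be the infimum of the constants $\lambda$ such that $\free M$ has the $\lambda$-BAP for every subset $M$ of every $N$-dimensional normed space. We have shown that $\lambda_N=1$ for $N\le3$, and that $1<\lambda_N\le\sqrt N$ for $N\ge4$. We do not know whether $\lambda_N$ tends to infinity.

\begin{thebibliography}{99}

\bibitem{AM} G.~Alberti and A.~Marchese, \emph{On the differentiability of Lipschitz functions with respect to measures in the Euclidean space}, Geom. Funct. Anal. \textbf{26} (2016), 1--66.

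\bibitem{AGPP} R.~J. Aliaga, C.~Gartland, C.~Petitjean and A.~Proch\'azka, \emph{Purely 1-unrectifiable metric spaces and locally flat Lipschitz functions}, Trans. Amer. Math. Soc. \textbf{375} (2022), 3529--3567.

\bibitem{dalet} A.~Dalet, \emph{Free spaces over some proper metric spaces}, Mediterr. J. Math. \textbf{12} (2015), 973--986.

\bibitem{DM} L.~De Masi and A.~Marchese, \emph{A refined Lusin type theorem for gradients}, arXiv:2411.15012.

\bibitem{DPR} G.~De Philippis and F.~Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. \textbf{184} (2016), 1017--1039.

\bibitem{enflo} P.~Enflo, \emph{A counterexample to the approximation problem in Banach spaces}, Acta Math. \textbf{130} (1973), 309--317.

\bibitem{fan} K.~Fan, \emph{Minimax theorems}, Proc. Nat. Acad. Sci. U.S.A. \textbf{39} (1953), 42--47.

\bibitem{GR} L.~Gennaioli and F.~Rindler, \emph{Concentration phenomena and the Vanishing Mass Conjecture}, arXiv:2608.20899.

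\bibitem{G} G.~Godefroy, \emph{A survey on Lipschitz-free Banach spaces}, Comment. Math. \textbf{55} (2015), 89--118.

\bibitem{GK} G.~Godefroy and N.~J. Kalton, \emph{Lipschitz-free Banach spaces}, Studia Math. \textbf{159} (2003), 121--141.

\bibitem{GO} G.~Godefroy and N.~Ozawa, \emph{Free Banach spaces and the approximation properties}, Proc. Amer. Math. Soc. \textbf{142} (2014), 1681--1687.

\bibitem{kakutani} S.~Kakutani, \emph{Some characterizations of Euclidean space}, Jpn. J. Math. \textbf{16} (1939), 93--97.

\bibitem{LP} G.~Lancien and E.~Perneck\'a, \emph{Approximation properties and Schauder decompositions in Lipschitz-free spaces}, J. Funct. Anal. \textbf{264} (2013), 2323--2334.

\bibitem{OAI} OpenAI, \emph{A uniformly discrete counterexample to bounded approximation in Lipschitz-free spaces}, preprint (2026), github.com/openai/math.

\bibitem{PS} E.~Perneck\'a and R.~J. Smith, \emph{The metric approximation property and Lipschitz-free spaces over subsets of $\R^N$}, J. Approx. Theory \textbf{199} (2015), 29--44.

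\bibitem{serre} D.~Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.

\bibitem{ST} R.~J. Smith and F.~Talimdjioski, \emph{Lipschitz-free spaces over manifolds and the Metric Approximation Property}, arXiv:2206.04953.

\bibitem{weaver} N.~Weaver, \emph{Lipschitz algebras}, 2nd ed., World Scientific, 2018.

\end{thebibliography}

\end{document}
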